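# Domino shuffling has dynamical exponent two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary domino shuffling with uniform weights, a growth model in the (2+1)-dimensional anisotropic KPZ class, at an arbitrary non-extremal slope. In the frame moving along the characteristic, a height fluctuation of wavelength $L$ is frozen up to time $L^2/(\log L)^C$ and has decorrelated at most times beyond $L^2$. Thus $z=2$. For a density-one set of times we also determine the space-time variance of the height, with its exact constant, and prove a central limit theorem.

## 1. Introduction

### The model

Index the faces of the square grid by $x\in\mathbb Z^2$. Put $(u_1,\dots,u_4)=(e_1,e_2,-e_1,-e_2)$ and $\Lambda=\{(x,t)\in\mathbb Z^3:x_1+x_2+t\text{ even}\}$. A trajectory is a function $h:\Lambda\to\mathbb R$, modulo constants, such that for $(x,t+1)\in\Lambda$,

$$h(x,t+1)-h(x+u_j,t)=(-1)^j\big(\eta_t(x,j)-\tfrac14\big),\qquad \eta_t(x,j)\in\{0,1\}.\tag{1}$$

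Read $\eta_t(x,j)$ as the occupation of the edge between the faces $x$ and $x+u_j$, an edge of *type* $j$. Then $\eta_t$ is a perfect matching, and the slices $t$ and $t+1$ together form its height function. In $\eta_t$, call the faces of slice $t+1$ *upper* and those of slice $t$ *lower*.

Given slice $t$, each $h(x,t+1)$ is chosen independently and uniformly among the one or two values allowed by (1). This is the deletion, sliding and creation rule of domino shuffling [EKLP], the case $a=1$ of [CT1].

Fix a slope $\rho$ with $|\rho_1|+|\rho_2|<\frac12$. The ergodic Gibbs measure $\pi_\rho$ is stationary [CT1, CT2], and we work with the two-sided stationary process. Its mean is $\rho\cdot x+vt$, and edges of type $j$ have probability

$$p_j=\tfrac14+(-1)^j(v-\rho\cdot u_j)>0 .$$

These satisfy $\sin\pi p_1\sin\pi p_3=\sin\pi p_2\sin\pi p_4$ [CKP], that is,

$$2\sin 2\pi v=\cos2\pi\rho_1-\cos2\pi\rho_2 .\tag{2}$$

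Put $V=\nabla v(\rho)$ and $\tilde h=h-\rho\cdot x-vt$. The characteristic through the origin is $x=-Vt$. Constants $c,C>0$ may depend on $\rho$ and on fixed test functions.

### What was known

Wolf [W] predicted that growth models with $\det D^2v\le0$ (the AKPZ class) have the exponents of the Edwards–Wilkinson equation: logarithmic fluctuations and $z=2$. The dynamical part is known as slow decorrelation along characteristics; see the survey [T2].

- For stationary lattice models, the known bound on fluctuations in time is the upper bound $O(\sqrt{\log t})$ [T1, CFT, CT1, CT2]. Such a bound does not determine $z$. Zhang [Z] proved the hydrodynamic limit of shuffling.
- Borodin and Ferrari [BF] proved Gaussian fluctuations for their dynamics with special initial data. Their determinantal formulas hold along space-like paths.
- Edwards–Wilkinson correlations along characteristics were obtained in [BCT, BCF], after a limit $q\to1$ that makes the dynamics Gaussian.
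- For the regularized continuum AKPZ equation, whose invariant measure is Gaussian, Cannizzaro, Erhard and Toninelli [CET] proved that the diffusivity is $(\log t)^{1/2+o(1)}$ in a Tauberian sense. They describe the question for lattice models as "entirely unexplored".
- Moulard's recent scaling limit [M] concerns two-dimensional ASEP, a different universality class with product invariant measures.

To my knowledge, $z$ has not been determined for any discrete AKPZ growth model at fixed parameters.

### Results

Let $\varphi$ be real with $\hat\varphi\in C_c^\infty(\mathbb R^2\setminus\{0\})$, and set

$$X_L(t)=L^{-2}\sum_{x:(x,t)\in\Lambda}\varphi\Big(\frac{x+Vt}L\Big)\tilde h(x,t).$$

For large $L$ the coefficients sum to zero, by Poisson summation. This is the normalization in which $X_L(0)$ converges to a Gaussian free field tested against $\varphi$.

**Theorem 1 ($z=2$).** For all large $L$ and all $t,T\ge1$,

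$$\mathbb E\big(X_L(t)-X_L(0)\big)^2\le C\,\frac{t(\log L)^C}{L^2},$$

$$\frac1T\sum_{t=1}^T\operatorname{Cov}\big(X_L(t),X_L(0)\big)^2\le C\,\frac{L^2}T+C\,\frac{(\log L)^C}{L^2}.$$

**Theorem 2 (space-time variance).** There is $e(t)\ge0$ with $\sum_{t\le T}e(t)^2\le CT$ such that, for all $(x,t)\in\Lambda$ with $t\ge3$,

$$\Big|\operatorname{Var}\big(h(x,t)-h(0,0)\big)-\frac1{\pi^2}\log\big(|x+Vt|+\sqrt t\big)\Big|\le C\log\log t+e(t).$$

**Theorem 3 (central limit theorem).** As $t\to\infty$ along a set of density one, uniformly in $|x|\le t$,

$$\frac{\tilde h(x,t)-\tilde h(0,0)}{\pi^{-1}\sqrt{\log(|x+Vt|+\sqrt t)}}\Longrightarrow\mathcal N(0,1).$$

So for almost all times the variance is $\sim\frac1{2\pi^2}\log t$ along the characteristic and $\sim\frac1{\pi^2}\log t$ along every other ray, as for the Edwards–Wilkinson equation.

The results have three limits. I do not identify the power of the logarithm in Theorem 1, which [CET] suggests is $\frac12$. I do not exclude the exceptional times. I treat uniform weights only.

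### Method

We show that the height current, minus its linear part, has the variance of space-time white noise up to logarithms. The scheme combines the multiscale replacement of Gonçalves and Jara [GJ] with forward and backward martingales [LZ]. It needs a Poincaré inequality (Section 3) and a second-order estimate for the current conditioned on the outside of a box (Section 4).

The second input is the main new step, because the boundary condition is random and there is no formula for the inverse Kasteleyn matrix. Decorrelation after time $L^2$ then comes from an exact stochastic wave equation for $h$.

## 2. Static facts and two identities

Let $\Gamma=\{x:x_1+x_2\text{ even}\}$. Its dual torus has fundamental domain $\mathbb D=\{|k_1|+|k_2|\le\pi\}$. Colour white the top right vertices of upper faces. The edge of type $j$ at a white vertex $w$ ends at $w+s_j$, where $(s_1,\dots,s_4)=(-e_2,-e_1,e_2,e_1)$. Put

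$$z_j=e^{2\pi i(p_1+\dots+p_j)},\qquad \omega_j=z_j-z_{j-1},\qquad K(w,w+s_j)=\omega_j,$$

with $z_0=z_4=1$. The $\omega_j$ are the sides of a cyclic quadrilateral and $\omega_1\omega_3=-\omega_2\omega_4$, so $K$ is a Kasteleyn matrix. Define

$$P(k)=\sum_j\omega_je^{ik\cdot s_j},\qquad K^{-1}(b,w)=\int_{[-\pi,\pi]^2}\frac{e^{ik\cdot(b-w)}}{P(k)}\frac{dk}{4\pi^2}.$$

Let $B_R$ be the set of faces within sup-distance $R$ of a given face, taken as the origin. Let $\mathcal F_R$ be generated by the edges that border no face of $B_R$. We use the following standard facts [CKP; KOS; GMT, §2].

**(F1)** $\pi_\rho$ is a local limit of dimer measures with weights $|\omega_j|$ on tori $\mathbb Z^2/n\Gamma$. Distinct edges $(w_i,b_i)$ are all present with probability $\prod_i K(w_i,b_i)\det[K^{-1}(b_i,w_l)]$. The function $P$ has exactly two zeros on the dual torus, both nondegenerate, and $|K^{-1}(b,w)|\le C/|b-w|$.

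**(F2)** Given $\mathcal F_R$, the matching is uniform on the graph $G$ formed by the edges bordering $B_R$, with the vertices matched outside deleted. The determinantal formula holds with $K_G^{-1}$, the inverse of the restriction of $K$ to $G$.

**(F3)** Within a slice, $\operatorname{Var}(h(x)-h(y))=\pi^{-2}\log(1+|x-y|)+O(1)$.

One zero of $P$ is $k^0=0$. Since $\bar\omega_j/\omega_j=-1/(z_jz_{j-1})$, there are $k^1$ and $\zeta$, with $\zeta^2=z_1z_2z_3z_4$, such that

$$\omega_je^{ik^1\cdot s_j}=\zeta\bar\omega_j\quad\text{for all }j.\tag{3}$$

This $k^1$ is the other zero.

**Diagonals.** The height increments between lower faces in direction $(1,-1)$ are, up to sign and a constant, the indicators that successive white vertices use an edge of type 3 or 4. By (F1) these indicators are determinantal, with kernel $\sum_{j=3,4}\omega_jK^{-1}(w+s_j,w')$. Integrating over $k_2$ at fixed $\vartheta=k_1-k_2$ shows that this kernel is the orthogonal Fourier projection $Q$ onto the arc $|\omega_3+\omega_4e^{i\vartheta}|>|\omega_1+\omega_2e^{-i\vartheta}|$. The other diagonals are analogous.

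Diagonal height differences are therefore distributed as shifted sums of independent Bernoulli variables. Bernstein's inequality and (F3) give, for $H=C_0\log L$ with $C_0$ large and $R\le L$,

$$\mathbb P\Big(\max_{x,y\in B_{R+1}}|\tilde h(x)-\tilde h(y)|>H\Big)\le L^{-10}.\tag{4}$$

**The current.** Let $q_j=\frac14+\frac12V\cdot u_j$, so that $\sum q_j=1$ and $\sum q_ju_j=V$. Define

$$W(x,t)=\tilde h(x,t+1)-\sum_jq_j\tilde h(x+u_j,t)=\sum_j(-1)^jq_j\big(\eta_t(x,j)-p_j\big).$$

The first identity is

$$\sum_j(-1)^jq_j\omega_j=0.\tag{5}$$

To prove it, vary $\rho$. The vectors $dp_j=(-1)^j(V-u_j)\cdot d\rho$ fill the plane

$$\sum_j dp_j=0,\qquad\sum_j(-1)^j\cot(\pi p_j)\,dp_j=0,$$

and they satisfy $\sum(-1)^jq_j\,dp_j=0$. The real and imaginary parts of $(\omega_j)$ lie in this plane, because $\cot(\pi p_j)\omega_j=i(z_j+z_{j-1})$. This gives (5).

Choose $d_0\in\Gamma$ with $\lambda_0=\cos(k^1\cdot d_0)\neq1$, and filter out the frequencies $\pm k^1$:

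$$J(x,t)=\frac{W(x+d_0,t)-2\lambda_0W(x,t)+W(x-d_0,t)}{2-2\lambda_0}.$$

**The wave equation.** Call a function of $\eta_t$ a *forward difference* if it has mean zero given slice $t$, and a *backward difference* if it has mean zero given slice $t+1$. Slices are taken modulo constants. By the Markov property, forward differences at distinct times are orthogonal, and so are backward differences.

Let $\Box h(x,t)=h(x,t+1)+h(x,t-1)-\frac12\sum_jh(x+u_j,t)$. Let $n_t$ be the number of horizontal minus vertical dimers of $\eta_t$ around the face $x$. By (1), $\Box h=(n_t-n_{t-1})/4$. Sliding a single dimer does not change this number. Hence

$$\Box h(x,t)=\xi_x(\eta_t)-\xi_x(\eta_{t-1}),$$

where $\xi_x$ is $\frac12$ if $x$ carries two horizontal dimers, $-\frac12$ if it carries two vertical dimers, and $0$ otherwise.

Flipping the face $x$ reverses $\xi_x$ and fixes $\xi_{x'}$ for the other faces of the same parity. So the first terms form an orthogonal family of forward differences, and the second terms an orthogonal family of backward differences. For finitely supported $f$ we get

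$$\mathbb E\Big|\sum f\,\Box h\Big|^2\le\sum|f|^2.\tag{6}$$

## 3. Decomposition into martingale differences

**Proposition 4.** Let $2\le R\le L$. Let $g$ be a function of the edges bordering $B_R$, with $\mathbb E[g|\mathcal F_R]=0$. Then $g=g^++g^-+g^0$, where all three are functions of the same edges and:

- $g^+$ has mean zero given all heights except those of the upper faces in $B_R$;
- $g^-$ has mean zero given all heights except those of the lower faces in $B_R$;
- $\|g^\pm\|_2\le CR(\log L)^4\|g\|_2$ and $\|g^0\|_2\le CL^{-5}\|g\|_\infty$.

In particular, $g^+$ is a forward difference and $g^-$ is a backward difference.

*Proof.* Condition on $\mathcal F_R$, and fix a face $x_0$ outside $B_R$ and adjacent to it. Let $\Omega$ be the set of configurations with $|\tilde h(x)-\tilde h(x_0)|\le H$ on $B_R$, with $H$ as in (4). If nonempty, $\Omega$ is an order interval of height functions. Let $\mu$ be uniform on $\Omega$, and let $\Pi_x$ be the $\mu$-conditional expectation that resamples the face $x$. We first prove

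$$\operatorname{Var}_\mu F\le CR^2H^7\sum_{x\in B_R}\|F-\Pi_xF\|_\mu^2.\tag{7}$$

We use the tower moves of [LRS] and the volume-fluctuation idea of [LT].

*Step 1: cubes and chains.* A *cube* is a pair $(x,z)$, with $z$ in the coset of $\mathbb Z$ in which $h(x)$ lies. It is *present* if $z\le h(x)$. It *rests on* $(x\pm e_1,z-\frac14)$ if $x$ is upper, and on $(x\pm e_2,z-\frac14)$ if $x$ is lower. Condition (1) says exactly that present cubes rest on present cubes; the constraints involving $\frac34$ follow by going round a vertex.

The centred height $z-\mathbb Eh(x)$ of a cube exceeds that of a cube it rests on by some $p_j$. So a descending sequence of cubes whose presence varies over $\Omega$ has length at most $CH$.

Let the successor of $(x,z)$ be $(x+e_2,z+\frac14)$ for upper $x$, and $(x+e_1,z+\frac14)$ for lower $x$. This partitions the cubes into *chains*. Given the other chains, the position of the top present cube of a chain ranges over an interval of length at most $CH$. The endpoints of this interval increase with the configuration. Let each chain be resampled uniformly at rate one. This dynamics is reversible for $\mu$.

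*Step 2: the drift of the number of cubes is a nonincreasing function on $\Omega$.* The drift is the sum over chains of (midpoint of the interval − position). Add one cube $\mathsf c$. Its own chain changes the drift by $-1$. It suffices to show that the endpoints of the other intervals rise by at most 2 in total. The constraints of $\Omega$ intersect each interval with a fixed one, which can only reduce the rises, so we ignore them.

By symmetry assume $\mathsf c$ lies over an upper face. Write $[a,b,n]$ for the cube displaced from $\mathsf c$ by $(a,b)$ in space and $n/4$ in height. Put $A=[1,-2,-1]$ and $B=[2,-1,1]$. Only two endpoints can change: the upper endpoint of the first chain below, and the lower endpoint of the second.

| First chain, ascending | $[0,-2,0]$ | $[0,-1,1]$ | $[1,-1,2]$ | $[1,0,3]$ |
|---|---|---|---|---|
| rests, outside its chain, on | $A$ | $\mathsf c$ | $B$ | $[1,1,2]$ |

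| Second chain, ascending | $[0,-1,-3]$ | $[1,-1,-2]$ | $[1,0,-1]$ | $[2,0,0]$ |
|---|---|---|---|---|
| supports, outside its chain | $[-1,-1,-2]$ | $A$ | $\mathsf c$ | $B$ |

The cubes $[1,1,2]$ and $[-1,-1,-2]$ lie in the chain of $\mathsf c$. The former is absent and the latter present, so each endpoint rises by at most 2. If the first rises by 2, then $B$ is present and the second does not move. If the second rises by 2, then $A$ is absent and the first does not move. This proves the claim.

*Step 3: spectral gap.* Couple two copies $h\le h'$ by the quantile coupling on each chain. Let $D\le CR^2H$ be the number of cubes in $h'\setminus h$.

From any such cube, descend within $h'\setminus h$ to a minimal one. This takes at most $CH$ steps, so there are at least $cD/H^3$ minimal cubes. Each can be added to $h$, and they lie in distinct chains.

In such a chain the two positions satisfy $p<p'$. Split each joint transition $(p,p')\to(p+1,q)$ into the two transitions $(p,p')\to(p+1,p')$ and $(p,p')\to(p,q)$, each at the original rate. This preserves the order and both marginals. Now $D\to D-1$ at rate at least $cD/H^4$, and by Step 2 the drift of $D$ is nonpositive.

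Use concavity of the square root and $\sqrt{D-1}\le\sqrt D-\frac12D^{-1/2}-\frac18D^{-3/2}$. The generator $\mathcal L$ of the coupling satisfies

$$\mathcal L\sqrt D\le-\frac{c}{H^4\sqrt D}\le-\frac{c}{R^2H^5}\sqrt D\qquad(D\ge1).$$

So the copies coalesce at exponential rate at least $c/(R^2H^5)$, which bounds the spectral gap from below. The Poincaré constant of a path of length $CH$ is at most $CH^2$, and each flip belongs to one chain. This gives (7).

*Step 4: parallel updates.* This step is the detectability lemma; compare [AAV]. The projections $\Pi_x$ and $\Pi_y$ commute unless $x,y$ are adjacent. Let $\Pi^+$ and $\Pi^-$ be their products over the upper and lower faces of $B_R$. Put $F_1=\Pi^+F$ and $F_2=\Pi^-F_1$.

Decompose $F_1=\sum_IF_I$ orthogonally over sets $I$ of lower faces, where $\Pi_yF_I=0$ for $y\in I$ and $\Pi_yF_I=F_I$ for the other lower $y$. Then $F_2=F_\emptyset$.

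Let $x$ be upper, with set of neighbours $N(x)$. The function $\sum_{I\subset N(x)}F_I$ is obtained from $F_1$ by projections commuting with $\Pi_x$, so $\Pi_x$ fixes it. Hence

$$\|F_2-\Pi_xF_2\|^2\le\sum_{\emptyset\ne I\subset N(x)}\|F_I\|^2 .$$

Summing over $x$ gives at most $4\|F_1-F_2\|^2$. Also $\|F_1-F_2\|\le\|F-\Pi^+F\|+\|F-\Pi^-F\|$. Applying (7) to $F_2$ yields

$$\operatorname{Var}_\mu F\le CR^2H^7\big(\|F-\Pi^+F\|^2+\|F-\Pi^-F\|^2\big).$$

*Step 5: duality.* We can therefore solve $(2-\Pi^+-\Pi^-)F=g-\mu(g)$. Put $g^\pm=F-\Pi^\pm F$ on $\Omega$, and $g^\pm=0$ elsewhere. These functions have the required conditional means, and

$$\|g^+\|_\mu^2+\|g^-\|_\mu^2=\langle g-\mu(g),F\rangle_\mu\le CR^2H^7\mu(|g|^2).$$

The remainder is $g^0=g1_{\Omega^c}+\mu(g)1_\Omega$. Since $g$ is conditionally centred, $|\mu(g)|\,\mathbb P(\Omega|\mathcal F_R)\le\|g\|_\infty\mathbb P(\Omega^c|\mathcal F_R)$. So $\|g^0\|_2^2\le2\|g\|_\infty^2\mathbb P(\Omega^c)$, and (4) finishes the proof. ∎

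## 4. The inverse Kasteleyn matrix under a random boundary condition

Put $\gamma=K_G^{-1}-K^{-1}$. We start from a crude bound on $\gamma$. We then show that $\gamma$ is essentially holomorphic, and that products of its values are controlled by conditional variances. Holomorphy lets us pass from the products back to $\gamma$.

**Lemma 5.** For interior vertices $b,w$ of the box, $\mathbb E|K_G^{-1}(b,w)|\le C$.

*Proof.* Let $Z$ denote partition functions with weights $a_j=|\omega_j|$. By Cramer's rule, $|K_G^{-1}(b,w)|\le Z(G\setminus\{b,w\})/Z(G)$. This ratio is a local function of the matching. On the torus $\mathbb Z^2/n\Gamma$, its mean is at most $Z_n(b,w)/Z_n$, where $Z_n(b,w)$ counts matchings with $b,w$ removed. It suffices to bound this uniformly in $n,b,w$. For adjacent $b,w$ this is immediate, so assume they are not adjacent.

Call the directions $e_1,e_2$ *forward*. If $b-e_2$ is matched backward, add a dimer from it to $b$. Otherwise $b-e_2$ is matched to $b+e_1-e_2$, so $b+e_1$ is matched forward, and we add a dimer from it to $b$. At bounded cost, we have replaced the hole at $b$ by a white vertex matched once forward and once backward.

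We now use a transfer matrix, in the spirit of [Li]. The white vertices form $n$ lines in direction $(1,-1)$, each labelled by $\mathbb Z/n$. The state of a line is its set of vertices matched forward. The transfer matrix is

$$\mathsf T=M_{a_3,a_4}\,\mathsf C\,M_{a_1,a_2}\,\mathsf C .$$

Here $\mathsf C$ is complementation, and $M_{a,a'}$ lets each point stay, with weight $a$, or move by one, with weight $a'$, without collisions. Each of the two defects inserts an operator that adds or removes one given site, which has norm one. Hölder's inequality for Schatten norms gives $Z_n(b,w)\le C\operatorname{Tr}|\mathsf T|^n$.

On $N$-element sets, $M_{a,a'}$ is the $N$-th exterior power of $a+a'U$, where $U$ is the cyclic shift with $U^n=(-1)^{N-1}$. It has the orthogonal eigenbasis $\det(z^s)_{z\in I,\,s\in\text{state}}$, where $I$ is a set of $N$ roots of $z^n=(-1)^{N-1}$. By Jacobi's complementary minor identity, $\mathsf C$ maps this vector to a multiple of the one indexed by $\{-\bar z:z\notin I\}$. So $\mathsf T$ is normal, and its eigenvalues have moduli

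$$\prod_{z\in I}\alpha(z)\prod_{z\notin I}\beta(z),\qquad\alpha=|a_3+a_4z|,\quad\beta=|a_1-a_2z| .$$

On the unit circle, $\alpha^2-\beta^2$ is affine in $\operatorname{Re}z$. By the quadrilateral inequalities it is positive at $1$ and negative at $-1$. So it has two simple zeros $z_*,\bar z_*$, and

$$\min(\alpha,\beta)/\max(\alpha,\beta)\le \exp\big(-c\operatorname{dist}(z,\{z_*,\bar z_*\})\big).$$

Let $\bar f$ be the mean of $f=\log\max(\alpha,\beta)$ on the circle. Since $f'$ has bounded variation, $\sum_{z^n=\epsilon}f(z)=n\bar f+O(1/n)$ for $\epsilon=\pm1$. Therefore

$$\operatorname{Tr}|\mathsf T|^n\le\sum_{\epsilon=\pm1}\prod_{z^n=\epsilon}(\alpha^n+\beta^n)\le Ce^{n^2\bar f}.$$

On the other hand, $Z_n$ is a permanent. It dominates the modulus of the determinant with edge entries $a_1,-a_2,a_3,a_4$, twisted by $\epsilon$ along the lines. A Fourier transform along the lines gives $Z_n\ge\prod_{z^n=\epsilon}|\alpha^n-\beta^n|$. For one choice of $\epsilon$, all roots are at angular distance at least $\pi/2n$ from $z_*$ and $\bar z_*$. Then $Z_n\ge ce^{n^2\bar f}$. ∎

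Let $\Delta_r\subset\mathbb C^4$ be the closed polydisc of radius $r$. Fix disjoint closed squares $U,U'\subset[-1,1]^2$. A *test function* has $C^4$ norm at most one and support in $U$ or in $U'$.

**Lemma 6.** There is $\theta\in(0,1)$ with the following property. Let $f,g$ be holomorphic and bounded by 1 on $\Delta_4$. Suppose $|\iint\phi(x)\psi(y)(fg)(x,y)\,dx\,dy|\le\varepsilon$ for all test functions $\phi$ on $U$ and $\psi$ on $U'$. Then

$$\sup_{\Delta_1}|f|\cdot\sup_{\Delta_1}|g|\le C\varepsilon^\theta .$$

*Proof.* We may assume $\varepsilon$ is small. Testing with bumps of width $s$ gives $|fg|\le C(s+\varepsilon s^{-12})$ on a fixed product of real intervals. Take $s=\varepsilon^{1/13}$. The two-constants theorem, applied in each variable in turn, gives $|fg|\le C\varepsilon^{\theta_1}$ on $\Delta_1$ for some $\theta_1>0$.

For $z\in\Delta_1$ we have $\Delta_1\subset z+\Delta_2\subset\Delta_4$. The function $\log|f|$ is plurisubharmonic and nonpositive. Hence $\log|f(z)|$ is at most $2^{-8}$ times the average of $\log|f|$ over $\Delta_1$. Add the same inequality for $g$ at any other point of $\Delta_1$. ∎

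**Proposition 7.** For large $R$ there are a radius $r\in[R/(\log R)^C,R/4]$, an event $\mathcal A\in\mathcal F_R$ with $\mathbb P(\mathcal A^c)\le CR^{-6}$, and random entire functions $\gamma_{\sigma\tau}$ on $\mathbb C^4$, for $\sigma,\tau\in\{0,1\}$, with the following properties. On $\mathcal A$, for $|b|_\infty,|w|_\infty\le R/2$,

$$\gamma(b,w)=\sum_{\sigma,\tau}e^{i(k^\sigma\cdot b-k^\tau\cdot w)}\gamma_{\sigma\tau}(b,w)+O(R^{-10}).\tag{8}$$

Moreover,

$$\mathbb E\Big[1_{\mathcal A}\sup_{\Delta_r}|\gamma_{\sigma\tau}|^2\Big]\le C\,\frac{(\log R)^2}{r^2}.\tag{9}$$

*Proof. Step 1: two Fourier modes.* Let $\gamma'$ equal $\gamma$ for $|b|_\infty,|w|_\infty\le R-3$, and zero otherwise. Let $\mathcal A=\{\max|\gamma'|\le R^{10}\}$. Lemma 5 and a union bound give $\mathbb P(\mathcal A^c)\le CR^{-6}$. From now on work on $\mathcal A$.

Take a real even cutoff $\chi$, supported in the unit disc and equal to 1 near 0, with the Gevrey bounds $|\partial^a\chi|\le C^{|a|+1}(|a|!)^2$. Put $\delta=(\log R)^3/R$. Let $\Theta_\sigma$ be the convolution, on either colour class, with multiplier $\chi((k-k^\sigma)/\delta)$. Put $\Theta=\Theta_0+\Theta_1$.

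Dividing the multiplier of $1-\Theta$ by $P$ gives a function whose derivatives are bounded by $C^{|a|+1}(|a|!)^2\delta^{-1-|a|}$. Its kernel is therefore $O(\delta^{-1}e^{-c\sqrt{\delta|x|}})$. For $|x|\ge R/4$ this is smaller than any power of $R$.

Now $K\gamma'$ vanishes unless its first argument is near the boundary of the box, and $\gamma'K$ vanishes unless its second argument is. So

$$\gamma'-\Theta\gamma'\Theta=(1-\Theta)\gamma'+\Theta\gamma'(1-\Theta)=O(R^{-10})$$

in the stated region.

The kernel of $\Theta_\sigma$ is $e^{ik^\sigma\cdot x}\check\chi_\delta(x)$, where $\check\chi_\delta$ is entire, real on $\mathbb R^2$, and bounded by $C\delta^2e^{\delta|\operatorname{Im}x|}$. Thus (8) holds with

$$\gamma_{\sigma\tau}(x,y)=\sum_{b,w}\check\chi_\delta(x-b)\,e^{-ik^\sigma\cdot b}\,\gamma'(b,w)\,e^{ik^\tau\cdot w}\,\check\chi_\delta(w-y).$$

Define the nondecreasing function $m(r)=r\max_{\sigma,\tau}\sup_{\Delta_r}|\gamma_{\sigma\tau}|$. It satisfies $m(1/\delta)\le R^{12}$.

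By (3), $\overline{\gamma(b,w)}=\zeta e^{-ik^1\cdot(b-w)}\gamma(b,w)$. Hence $\overline{\gamma_{01}(\bar z)}=\zeta\gamma_{10}(z)$. So $\gamma_{\sigma\tau}$ and $\gamma_{\tau\sigma}$ have the same supremum on each $\Delta_r$.

*Step 2: products are covariances.* By (3), the two vectors $(\omega_je^{ik^\tau\cdot s_j})_j$ are linearly independent. Choose $c_j^\sigma$ with $\sum_jc^\sigma_j\omega_je^{ik^\tau\cdot s_j}=1_{\sigma=\tau}$, and set

$$N_r^\sigma(\phi)=\sum_w\phi(w/r)\sum_jc_j^\sigma\,1\{(w,w+s_j)\text{ is a dimer}\},$$

$$Y_r=r^{-2}\sup_{\sigma,\phi}\operatorname{Var}\big(N_r^\sigma(\phi)\,\big|\,\mathcal F_R\big).$$

The supremum is over test functions. By (F1), edge covariances are $O(\text{distance}^{-2})$. So a linear statistic with bounded coefficients in a box of size $r$ has variance at most $Cr^2\log r$. Expand $\phi$ in a Fourier series on $[-2,2]^2$; its coefficients are $O((1+|n|)^{-4})$. Cauchy–Schwarz then gives $\mathbb EY_r\le C\log r$.

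Consider the radii $r=4^{-n}/\delta\ge\sqrt R$ with $n\ge1$. Let $Y=1+\sum Y_r$ over these radii, so that $\mathbb EY\le C(\log R)^2$.

Fix such an $r$ and write $m=m(4r)$. For $w\in rU$ and $w'\in rU'$, the conditional covariance of the edges $(w,w+s_i)$ and $(w',w'+s_j)$ is

$$-\omega_i\omega_jK_G^{-1}(w+s_i,w')\,K_G^{-1}(w'+s_j,w).$$

By (8), (F1) and Cauchy's estimate,

$$K_G^{-1}(w+s_i,w')=\sum_{\sigma,\tau}e^{i(k^\sigma\cdot(w+s_i)-k^\tau\cdot w')}\gamma_{\sigma\tau}(w,w')+O\Big(\frac1r+\frac m{r^2}\Big),$$

and similarly for the other factor. Multiply by $c_i^\sigma c_j^\tau$ and sum over $i,j$. The result is

$$-\sum_{\sigma',\tau'}e^{i(k^\sigma-k^{\sigma'})\cdot w+i(k^\tau-k^{\tau'})\cdot w'}\gamma_{\sigma\tau'}(w,w')\gamma_{\tau\sigma'}(w',w)+O\Big(\frac{1+m+m^2/r}{r^2}\Big).$$

Now sum against $\phi(w/r)\psi(w'/r)$. Summation by parts gains a factor $1/r$ in every oscillating term. The remaining term is a Riemann sum. The full sum is the conditional covariance of $N_r^\sigma(\phi)$ and $N_r^\tau(\psi)$, which is at most $r^2Y$ in modulus. We obtain

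$$\Big|\iint\phi(x)\psi(y)\,r^2\gamma_{\sigma\tau}(rx,ry)\gamma_{\tau\sigma}(ry,rx)\,dx\,dy\Big|\le C\big(Y+m+m^2/r\big).$$

*Step 3: iteration.* Lemma 6 gives

$$\frac{m(r)^2}{m^2}\le C\Big(\frac Y{m^2}+\frac1m+\frac1r\Big)^\theta .$$

Put $\tilde m(\cdot)=m(\cdot)/\sqrt Y$. Recall that $Y\ge1$ and $m\le R^{12}\le r^{24}$. If $\tilde m(4r)\ge1$, the bracket is at most $3\tilde m(4r)^{-1/24}$. Hence

$$\tilde m(r)\le C\,\tilde m(4r)^{1-\theta/48}.$$

If $\tilde m(4r)\le1$, the same inequality holds by monotonicity. Start from $\tilde m(1/\delta)\le R^{12}$ and iterate $C\log\log R$ times. We reach a deterministic radius $r\ge R/(\log R)^C$ at which $m(r)\le C\sqrt Y$. This is (9). ∎

**Corollary 8.** For $J$ at the centre of the box, $\|\mathbb E[J|\mathcal F_R]\|_2\le C(\log R)^CR^{-2}$.

*Proof.* The conditional mean of a centred edge indicator is $\omega_j\gamma(w+s_j,w)$. On $\mathcal A$, insert (8) and replace each $\gamma_{\sigma\tau}(\cdot,\cdot)$ by $\gamma_{\sigma\tau}(0,0)$. By Cauchy's estimate and (9), the error in $L^2$ is at most $Cr^{-2}\log R$. The terms with $\sigma=\tau$ now cancel by (5) and (3). The terms with $\sigma\ne\tau$ have frequency $\pm k^1$, so the filter defining $J$ removes them. The event $\mathcal A^c$ contributes $O(R^{-3})$. ∎

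## 5. Proofs of Theorems 1 and 2

**Proposition 9.** For finitely supported $f$ and all large $L$,

$$\Big\|\sum_{x,t} f(x,t)J(x,t)\Big\|_2\le C(\log L)^C\big(\|f\|_{\ell^2}+L^{-2}\|f\|_{\ell^1}\big).$$

*Proof.* Let $R_i=2^iR_0$, with $R_0$ a large constant, and choose $n$ with $R_n\in(L/2,L]$. Write $J=\sum_{i\le n}g_i+\mathbb E[J|\mathcal F_{R_n}]$, where

$$g_0=J-\mathbb E[J|\mathcal F_{R_0}],\qquad g_i=\mathbb E[J|\mathcal F_{R_{i-1}}]-\mathbb E[J|\mathcal F_{R_i}].$$

The graph $G$ is determined by the edges bordering the box, so Proposition 4 applies to $g_i$. With Corollary 8 it gives $\|g_i^\pm\|_2\le C(\log L)^C/R_i$.

Two space-time translates of $g_i^+$ are orthogonal unless they have the same time and lie within distance $CR_i$. The same holds for $g_i^-$. So each of these terms contributes at most $CR_i\|g_i^\pm\|_2\|f\|_{\ell^2}$. Bound the contributions of the $g_i^0$ and of $\mathbb E[J|\mathcal F_{R_n}]$ by the triangle inequality. ∎

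The increments of $\tilde h$ are stationary on $\Lambda$, and their spatial covariances tend to zero. So there is a spectral measure $S$ on $(\mathbb D\setminus\{0\})\times[-\pi,\pi]$ such that, whenever $\sum f=0$,

$$\mathbb E\Big|\sum f\tilde h\Big|^2=\int|\hat f|^2\,dS,\qquad\hat f(k,\nu)=\sum f(x,t)e^{i(k\cdot(x+Vt)+\nu t)}.$$

Here $\nu$ is the frequency in the moving frame. For dyadic $\kappa$ let $A_\kappa=\{\kappa/2<|k|\le\kappa\}$.

**Proposition 10.** For all $\kappa$, $S(A_\kappa)\le C$. For small $\kappa$:

(a) $S(A_\kappa\cap\{|\nu|>s\})\le C\kappa^2|\log\kappa|^C/s$ for all $s>0$;

(b) on $A_\kappa\cap\{|\nu|\le c\kappa\}$, the measure $S$ has a density bounded by $C\kappa^{-4}$.

*Proof.* Let $\mu_n$ be uniform on $\{a(1,1)+b(1,-1):0\le a,b<n\}$, with $n=\lceil c/\kappa\rceil$. Let $f_\pm$ be $\mu_n$ minus its translate by $n(1,\pm1)$. By (F3), $\sum f_\pm\tilde h(\cdot,0)$ has bounded variance. Also $|\hat f_+|^2+|\hat f_-|^2\ge c$ on $A_\kappa$. Hence $S(A_\kappa)\le C$.

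(a) For small $k$, the multiplier taking $\tilde h$ to $J$ has modulus at least

$$\tfrac12\Big|e^{i(k\cdot V+\nu)}-\sum_jq_je^{ik\cdot u_j}\Big|\ge c|\nu|-C|k|^2 .$$

Let $\kappa^2\le s\le\pi$. Take $f$ to be the indicator of $\{0\le t\le c/s,\ |x+Vt|\le c/\kappa\}$. This set has $N\asymp1/(\kappa^2s)$ points, and $|\hat f|\ge N/2$ when $|k|\le\kappa$ and $|\nu|\le s$. Proposition 9 with $L=N$ gives

$$\int_{A_\kappa\cap\{|\nu|\le s\}}\nu^2\,dS\le C\frac{(\log N)^C}N+C\kappa^4\le C\kappa^2s|\log\kappa|^C .$$

Summing over dyadic ranges of $|\nu|$ proves (a). For $s<\kappa^2$ it follows from $S(A_\kappa)\le C$.

(b) Put $c_i=\cos2\pi\rho_i$. Since $|\rho_1|+|\rho_2|<\frac12$, we have $c_1+c_2>0$. By (2),

$$|V|^2=\frac{2-c_1^2-c_2^2}{4-(c_1-c_2)^2}<\frac12 .$$

So for small $k$ and $|\nu|\le c|k|$, the multiplier of $\Box$ satisfies

$$2\cos(k\cdot V+\nu)-\cos k_1-\cos k_2\ge c|k|^2 .$$

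By (6), the square of this multiplier times $S$ is dominated by normalized Lebesgue measure. ∎

We record two consequences. Integrating (a) gives

$$\int_{A_\kappa}\min(1,\nu^2t^2)\,dS\le Ct\kappa^2|\log\kappa|^C.\tag{10}$$

Next put $E_\kappa(t)=\sup_{|\psi|\le1}\big|\int_{A_\kappa}\psi(k)e^{i\nu t}\,dS\big|$. By (a), the region $|\nu|>c\kappa$ contributes at most $C\kappa|\log\kappa|^C$. For the remaining region, use Cauchy–Schwarz in $k$ and Parseval in $t$. The sum over $t$ of its squared contribution is at most $C\kappa^2$ times the squared $L^2$ norm of the density. By (b) and $S(A_\kappa)\le C$, this is at most $C\kappa^{-2}$. Thus

$$\frac1T\sum_{t\le T}E_\kappa(t)^2\le\frac C{\kappa^2T}+C\kappa^2|\log\kappa|^C.\tag{11}$$

For the finitely many $\kappa$ that are not small we use $E_\kappa\le C$.

**Proof of Theorem 1.** By Poisson summation, for large $L$ the transform of the coefficients of $X_L(t)$ is $\frac12\hat\varphi(Lk)e^{i\nu t}$. It is supported on a bounded number of annuli with $\kappa\asymp1/L$. Apply (10) and (11). ∎

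**Proof of Theorem 2.** Let $e(t)=\sum_{\kappa\ge t^{-1/2}}E_\kappa(t)$. By (11) and Minkowski's inequality, $\sum_{t\le T}e(t)^2\le CT$. With $y=x+Vt$, the variance equals $2\int(1-\cos(k\cdot y+\nu t))\,dS$. Split the integral into three regions.

- For $|k|\le t^{-1/2}(\log t)^{-C_1}$, with $C_1$ large, dropping $\nu t$ costs $O(1)$. This follows from (10) and Cauchy–Schwarz on each annulus.
- The annuli between this radius and $t^{-1/2}$ have total mass $O(\log\log t)$.
- For $|k|>t^{-1/2}$, the cosine contributes $O(1+e(t))$.

Up to these errors, the variance equals

$$I=2\int_{|k|\le t^{-1/2}}(1-\cos k\cdot y)\,dS+2S(|k|>t^{-1/2}).$$

Let $\mu$ be $\mu_{\lceil\sqrt t\rceil}$ translated by a point of $\Gamma$ nearest to $y$. Then $\hat\mu(k)=e^{ik\cdot y}+O(|k|\sqrt t)$ and $|\hat\mu(k)|\le C/(|k|\sqrt t)$. Since $S(A_\kappa)\le C$,

$$I=2\int(1-\operatorname{Re}\hat\mu)\,dS+O(1)=\sum_z\mu(z)\operatorname{Var}\big(h(z,0)-h(0,0)\big)+O(1).$$

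By (F3) this is $\pi^{-2}\log(|y|+\sqrt t)+O(1)$. Multiplying $e$ by a constant completes the proof. ∎

## 6. Proof of Theorem 3

Let $d=(1,-1)$. A *segment statistic* of length $n$ is a sum $N$ of $n$ consecutive centred height increments between lower faces in direction $d$, with coefficients in $[-1,1]$. Part (a) of the next lemma is a form of the Costin–Lebowitz theorem [CL].

**Lemma 11.** Let $\lambda$ be real and small.

(a) $\log\mathbb Ee^{i\lambda N}=-\frac12\lambda^2\operatorname{Var}N\,(1+O(\lambda))$, uniformly in $N$.

(b) Fix $\varepsilon>0$. If the segment starts at the centre of $B_R$ and $n\le R^{1-\varepsilon}$, then $\mathbb E[e^{i\lambda N}|\mathcal F_R]-\mathbb Ee^{i\lambda N}\to0$ in $L^1$ as $R\to\infty$, uniformly in $N$ and $\lambda$.

*Proof.* Let $f$ be the operator of multiplication by the coefficients. Before centring, the characteristic function is $\det(1+uQ)$ with $u=e^{i\lambda f}-1$. It equals the determinant of $A_\lambda=Qe^{i\lambda f}Q$ on the range of $Q$. Its logarithmic derivative is

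$$i\operatorname{Tr}(QfQ)+i\operatorname{Tr}\big(A_\lambda^{-1}Qe^{i\lambda f}(1-Q)fQ\big).$$

The first term is removed by centring. We have $\operatorname{Var}N=\|(1-Q)fQ\|_{HS}^2=\frac12\|[f,Q]\|^2_{HS}$ and $\|[f^m,Q]\|_{HS}\le m\|[f,Q]\|_{HS}$. So the second term is $-\lambda\operatorname{Var}N\,(1+O(\lambda))$, which proves (a).

Given $\mathcal F_R$, the kernel on the segment is $Q+Q'$, where $Q'(w,w')=\sum_{j=3,4}\omega_j\gamma(w+s_j,w')$. Insert (8) and expand $\gamma_{\sigma\tau}$ in its Taylor series. Each monomial gives a matrix of rank one. So on $\mathcal A$, the trace norm of $Q'$ is at most $Cn\max_{\sigma,\tau}\sup_{\Delta_r}|\gamma_{\sigma\tau}|+o(1)$. By (9) this tends to zero in probability. Finally,

$$\det(1+u(Q+Q'))=\det(1+uQ)\det\big(1+(1+uQ)^{-1}uQ'\big),$$

where $\|u\|\le\frac12$ and the first factor has modulus at most 1. This proves (b). ∎

Fix $\lambda\in\mathbb R$ and a small $\varepsilon>0$. For $T\le t\le2T$ and $|x|\le t$, define $a$ by $|x+Vt|+\sqrt t=T^a$. Then $\frac12\le a\le1+o(1)$. Ignoring integer parts, set

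$$r=T^{1/2-\varepsilon},\qquad R=T^{1/2-\varepsilon/2},\qquad r'=rT^{n\varepsilon},\qquad n=\lfloor(a-\tfrac12)/\varepsilon\rfloor .$$

Thus $T^{a-2\varepsilon}\le r'\le T^{a-\varepsilon}$, and $r'$ takes $O(1/\varepsilon)$ values.

Write $h_r(x,t)=r^{-1}\sum_{0\le j<r}\tilde h(x+jd,t)$. Let $x'=x+2Rd$, and let $y'\in\Gamma$ be nearest to $x'+Vt$. Define four segment statistics:

$$Z_1=\tilde h(x,t)-h_r(x,t),\qquad Z_2=h_r(x',t)-h_{r'}(x',t),$$

$$Z_3=h_{r'}(0,0)-\tilde h(0,0),\qquad Z_2'=h_r(y',0)-h_{r'}(y',0).$$

**Approximation.** We have

$$\tilde h(x,t)-\tilde h(0,0)-(Z_1+Z_2+Z_3)=[h_r(x,t)-h_r(x',t)]+[h_{r'}(x',t)-h_{r'}(0,0)],$$

$$Z_2-Z_2'=[h_r(x',t)-h_r(y',0)]-[h_{r'}(x',t)-h_{r'}(y',0)].$$

Each bracket compares two averages of equal length. Their separation, in the parabolic distance of Theorem 2, is at most $CT^{2\varepsilon}$ times that length. For $f$ of total mass zero,

$$\operatorname{Var}\sum f\tilde h=-\tfrac12\sum_{p,q}f(p)f(q)\operatorname{Var}(h(p)-h(q)).$$

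So by Theorem 2 and (F3), each bracket has variance at most $C(\varepsilon\log T+\log\log T+e(t))$.

Put $F_i=\exp(i\lambda Z_i/\sqrt{\log T})$, and define $F_2'$ likewise.

**Decoupling in time.** Take the box $B_R$ centred at $x$ in $\eta_t$. Apply Proposition 4, with $L=T$, to $g=F_1-\mathbb E[F_1|\mathcal F_R]$. The variable $F_2$ is $\mathcal F_R$-measurable. Hence $F_2g^+$ is a forward difference and $F_2g^-$ is a backward difference.

The forward difference is orthogonal to $F_3$. For any choice $x=x(t)$, the backward differences at distinct times are mutually orthogonal. Apply Bessel's inequality to each of the $O(1/\varepsilon)$ possible variables $F_3$. This gives

$$\sum_{t=T}^{2T}\sup_x\big|\mathbb E[F_3F_2g^-]\big|^2\le C\varepsilon^{-1}R^2(\log T)^8=o(T).$$

The term $g^0$ is negligible. Together with Lemma 11(b), we obtain

$$\mathbb E[F_1F_2F_3]=\mathbb EF_1\,\mathbb E[F_2F_3]+o(1),$$

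in the sense that the supremum over $x$ of the error has average $o(1)$ over $t$.

**Decoupling in space.** Replace $F_2$ by $F_2'$, using the approximation above. If $n=0$, then $F_2'=1$. If $n\ge1$, then $|y'|\ge cr'T^\varepsilon$, so the segment of $Z_2'$ lies outside the box of radius $r'T^{\varepsilon/2}$ around the origin. Lemma 11(b) then gives $\mathbb E[F_2'F_3]=\mathbb EF_2'\,\mathbb EF_3+o(1)$.

**Conclusion.** By (F3), the variances of $Z_1,Z_2',Z_3$ are, up to $O(1)$,

$$\frac{\log r}{2\pi^2},\qquad\frac{\log(r'/r)}{2\pi^2},\qquad\frac{\log r'}{2\pi^2}.$$

Their sum is $\pi^{-2}(a+O(\varepsilon))\log T$. Apply Lemma 11(a), let $T\to\infty$, and then let $\varepsilon\to0$. We get

$$\frac1T\sum_{t=T}^{2T}\sup_{|x|\le t}\Big|\mathbb E\exp\Big(i\lambda\frac{\tilde h(x,t)-\tilde h(0,0)}{\sqrt{\log T}}\Big)-e^{-\lambda^2a/2\pi^2}\Big|\longrightarrow0 .$$

A diagonal argument gives a set of times of density one along which the supremum tends to zero for every rational $\lambda$, and along which $e(t)\le\log t$. Theorem 2 gives tightness along this set. Since $a$ stays in a compact subset of $(0,\infty)$, Theorem 3 follows. ∎
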